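# Algebraic relations among values of the geometric Γ-function at algebraic arguments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson, Brownawell and Papanikolas determined the algebraic relations among the values of Thakur's geometric Γ-function at points of $k=\mathbb F_q(T)$. We determine the relations among its values at all points of $\bar k$, separable or not: they all come from the standard functional equations. The same holds for Goss's two-variable Γ-function. In particular $\Gamma(\beta)$ is transcendental for every $\beta\in\bar k\setminus\mathbb F_q[T]$. We also prove the Carlitz analogue of Schanuel's conjecture for algebraic multiples of the Carlitz period.

## 1. Introduction

Let $A=\mathbb F_q[T]$, of characteristic $p$. Let $A_+$ be the set of monic polynomials and $A_{<N}$ the space of polynomials of degree $<N$. Put $\varphi(f)=\#(A/f)^\times$. Let $k=\mathbb F_q(T)\subset\bar k\subset\mathbb C_\infty$, with $|T|=q$, and fix $\tilde T$ with $\tilde T^{q-1}=-T$. Put
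$$\Pi(z)=\prod_{a\in A_+}\Big(1+\frac za\Big)^{-1},\qquad \Gamma(z)=\frac{\Pi(z)}z,\qquad \varpi=T\tilde T\prod_{j\ge1}(1-T^{1-q^j})^{-1},$$
$$\mathbf e(z)=\exp_C(\varpi z)=\varpi z\prod_{0\ne a\in A}\Big(1-\frac za\Big).$$
The function $\mathbf e$ is $\mathbb F_q$-linear, satisfies $\mathbf e(Tz)=T\mathbf e(z)+\mathbf e(z)^q$, and maps $k$ into $\bar k$.

### Known results

Brownawell and Papanikolas [BP], extending work of Thakur [Th] and Sinha, proved that $\Gamma(x)$ is transcendental for $x\in k\setminus A$. Let $f\in A_+$ have positive degree. The main theorem of [ABP] is equivalent to the statement that $\varpi$ and the finite values $\Gamma(x)$, $x\in f^{-1}A$, generate a field of transcendence degree $1+\frac{q-2}{q-1}\varphi(f)$ over $\bar k$.

Carlitz zeta values were adjoined in [CPY], and the arithmetic Γ-function was treated in [CPTY]. The most general result on Γ-values is due to Wei. For $\nu=\sum\nu_Mq^M\in\mathbb Z_p$ with $0\le\nu_M<q$, put
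$$\Gamma_{\rm ari}(\nu+1)=\prod_{M}\prod_{j<M}(1-T^{q^j-q^M})^{\nu_M},\qquad
\Gamma(z,\nu+1)=\frac{\prod_{a\in A_+}(1+z/a)^{-\nu_{\deg a}}}{z\,\Gamma_{\rm ari}(\nu+1)}.$$
Let $E_{f,\ell}$ be the field generated over $\bar k$ by the finite values $\Gamma(x)$, $\Gamma_{\rm ari}(\nu)$, $\Gamma(x,\nu)$ with $x\in f^{-1}A$ and $\nu\in(q^\ell-1)^{-1}\mathbb Z$. Then [W1, Theorem 1.1.1] states that
$$\operatorname{trdeg}_{\bar k}E_{f,\ell}=1+\Big(\ell-\frac1{q-1}\Big)\varphi(f).\tag{W}$$

All these results concern rational arguments. Recent work treats $v$-adic analogues [W2] and polygamma functions attached to other Γ-functions [Ha]. For $q>2$, I know of no earlier transcendence result for $\Gamma(\beta)$ with $\beta\in\bar k\setminus k$.

Denis [D1] formulated Schanuel's conjecture for $\exp_C$. It is known for algebraic arguments (Thiery) and for logarithms of algebraic numbers (Papanikolas). Denis also proved that $\varpi$ and $\exp_C(1)$ are algebraically independent for $q\ge3$. See the survey in [Pe, §2]. The transcendence of a single value $\mathbf e(\alpha)$, $\alpha\in\bar k\setminus k$, follows from the Gelfond–Schneider theorem of Wade and Yu.

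### New results

Let $\mathcal E=\bigcup_{f,\ell}E_{f,\ell}$. This field contains $\varpi$ and all the Γ-values above. For $\ell\ge1$ and $i\in\mathbb Z/\ell$ put
$$\Pi_i(z)=\prod_{a\in A_+,\ \deg a\equiv i\ (\ell)}\Big(1+\frac za\Big)^{-1}.$$
For $\ell=1$ this is $\Pi(z)$. If $\nu\in\mathbb Q\cap\mathbb Z_p$, the digits of $\nu-1$ are eventually periodic. So for suitable $\ell$, the function $\Gamma(z,\nu)$ is a monomial in the $\Pi_i(z)$ times an element of $\mathcal E(z)$.

Call $\xi,\xi'\in\bar k\setminus k$ *equivalent* if $\xi'\in k\xi+k$.

**Theorem 1.**

(i) *If $1,\alpha_1,\dots,\alpha_s\in\bar k$ are linearly independent over $k$, then $\mathbf e(\alpha_1),\dots,\mathbf e(\alpha_s)$ are algebraically independent over $\mathcal E$.*

(ii) *Let $\ell\ge1$ and let $\xi_1,\dots,\xi_n\in\bar k\setminus k$ be pairwise inequivalent. Then the numbers*
$$\Pi_i\big(\epsilon(\xi_j+r)\big),\qquad 1\le j\le n,\quad r\in k,\ |r|<1,\quad (\epsilon,i)\in(\mathbb F_q^\times\times\mathbb Z/\ell)\setminus\{(1,0)\},$$
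*are algebraically independent over $\mathcal E(\mathbf e(\beta):\beta\in\bar k)$.*

One pair $(\epsilon,i)$ must be omitted because of the reflection formula.

**Corollary 2.** *Let $\xi_1,\dots,\xi_n\in\bar k\setminus k$ be pairwise inequivalent, spanning a $k$-subspace of dimension $s$ in $\bar k/k$.*

(a) *Each $\Gamma(\xi_j)$ is transcendental over $\mathcal E$. Hence $\Gamma(\beta)\notin\bar k$ for every $\beta\in\bar k\setminus A$.*

(b) *If $q>2$, then $\Gamma(\xi_1),\dots,\Gamma(\xi_n)$ are algebraically independent over $\mathcal E$.*

(c) *Let $f\in A_+$ have positive degree. The field generated over $\bar k$ by $\varpi$ and the finite values of $\Gamma$ on $f^{-1}A\cup\bigcup_j(\mathbb F_q^\times\xi_j+f^{-1}A)$ has transcendence degree*
$$1+s+(q-2)\Big(\frac{\varphi(f)}{q-1}+n\,q^{\deg f}\Big).$$

The case $n=0$ of (c) is the theorem of [ABP]. The next corollary says that every relation over $\mathcal E$ among Γ-values at irrational algebraic points is the specialization of a functional equation. Its proof derives that equation from the standard ones.

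**Corollary 3.** *Let $1,\alpha_1,\dots,\alpha_s\in\bar k$ be linearly independent over $k$. Let $L_1,\dots,L_n$ be nonconstant affine forms over $k$ in $z=(z_1,\dots,z_s)$. There are $\rho_j\in k(z)^\times$, finite and nonzero at $\alpha$, such that the functions $F_j(z)=\rho_j(z)\Gamma(L_j(z))$ satisfy, for every $Q\in\mathcal E[X_1,\dots,X_n]$,*
$$Q(F_1(\alpha),\dots,F_n(\alpha))=0\iff Q(F_1(z),\dots,F_n(z))\equiv0 .$$
*The same holds with $\Gamma(L_j(z),\nu_j)$, $\nu_j\in\mathbb Q\cap\mathbb Z_p$, in place of $\Gamma(L_j(z))$.*

### Method

We do not use $t$-motives. We study algebraic points $x_N$ whose coordinates are values of Carlitz polynomials and partial products of the Γ-values.

An algebraic relation among the Γ-values puts the $x_N$ on a fixed analytic hypersurface. An auxiliary polynomial then puts each $x_N$ on an algebraic hypersurface over $\mathbb F_q$ of degree $N^{O(1)}$ (§4). This is a form of Mahler's method, which Denis [D2] applied to Carlitz logarithms (see also [Es]). Treating partial products as extra variables is an idea of Loxton–van der Poorten and Adamczewski–Faverjon [AF].

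Here the recursion is nonlinear. Moreover the heights are $O(Nq^N)$, while the precision has order only $q^N$. So the auxiliary polynomial must vary with $N$, and we need a quantitative zero estimate (§§5–6). That estimate is the main new step. Its stabilizer argument is modelled on the Lang–Serre–Hindry approach to the Manin–Mumford conjecture [Hi].

We use the following consequences of Weil's Riemann hypothesis [Ro].

* **(R1)** A function field with constant field $\mathbb F_q$ has $(1+o(1))q^d/d$ places of degree $d$.
* **(R2)** Each class in $(A/f)^\times$ contains $(1+o(1))q^d/(d\varphi(f))$ monic primes of degree $d$.
* **(R3)** Let $\chi\ne1$ be a primitive Dirichlet character of conductor $g$. The polynomial $L(X,\chi)=\sum_{c\in A_+,\,\deg c<\deg g}\chi(c)X^{\deg c}$ has no zero with $|X|=1$, except $X=1$ when $\chi$ is trivial on $\mathbb F_q^\times$.

## 2. Carlitz polynomials

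Let $D_N$ be the product of the monic polynomials of degree $N$. Put
$$\Psi_N(z)=D_N^{-1}\prod_{a\in A_{<N}}(z-a),\qquad y_N=T^{q^{N+1}},\qquad \eta_N=\tilde T^{-q^{N+1}},$$
so that $y_N=-\eta_N^{1-q}$. The polynomial $\Psi_N$ is $\mathbb F_q$-linear of degree $q^N$. By [ABP, §5.3.3],
$$1+\Psi_N(z)=\prod_{a\in A_+,\ \deg a=N}\Big(1+\frac za\Big),\qquad \Psi_{N+1}=\frac{\Psi_N^q-\Psi_N}{y_N-T}.\tag{1}$$
We also have
$$\Psi_{N+1}(Tz)=T\Psi_{N+1}(z)+\Psi_N(z)^q.\tag{2}$$
Indeed, $\Psi_{N+1}(Tz)-T\Psi_{N+1}(z)$ is $\mathbb F_q$-linear with no linear term, so it is a $q$-th power in $\bar k[z]$. It vanishes on $A_{<N}$ and has the same leading term as $\Psi_N^q$.

Next,
$$\eta_N\,\mathbf e(z)=-\Psi_N(z)\prod_{M\ge N}\frac{1-\Psi_M(z)^{q-1}}{1-T/y_M}.\tag{3}$$
For $N=0$ this is the product formula for $\mathbf e$, since $\prod_{\epsilon\in\mathbb F_q^\times}(1+\epsilon X)=1-X^{q-1}$. The general case follows by induction from (1) and $\eta_{N+1}=-\eta_N/y_N$. In particular $\Psi_N(z)=O(|\eta_N|)$ for fixed $z$.

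Let $f\in A_+$ have positive degree and put $\theta_N=\Psi_N(1/f)$. By [ABP, Theorem 5.4.4(i) and §5.2.8], $\theta_N$ is a finite sum $\sum_j c_j^{q^{N+1}}\mathbf e(b_j/f)$, where $b_j\in A$ and $c_j\in\tilde T^{-1}\mathbb F_q[[1/T]]$ do not depend on $N$. Hence
$$\theta_N=\vartheta(\eta_N)\quad\text{for all }N,\tag{4}$$
where $\vartheta$ is a power series with zero constant term and coefficients in $\mathbf e(f^{-1}A)$. This finite Galois-stable set lies in $A[\mathbf e(1/f)]$. Its elements are separable and integral over $A$, and have absolute value at most $|\tilde T|\le q$ [ABP, §5.2].

**Transition polynomials.** Let $y$ be a variable and $K_0=\mathbb F_q(T,y)$. Define $\mathbb F_q$-linear polynomials in $K_0[w]$ by
$$G_0=w,\qquad G_{m+1}=\frac{G_m^q-G_m}{y^{q^m}-T},$$
$$G_{m,1}=G_m,\qquad G_{m,T^{j+1}}=T\,G_{m,T^j}+G_{m-1,T^j}^{\,q}\quad(0\le j<m).$$
Define $G_{m,a}$ for all $a\in A$ of degree $\le m$ by $\mathbb F_q$-linearity in $a$. By (1) and (2),
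$$G_{m,a}(\Psi_N(z))\big|_{y=y_N}=\Psi_{N+m}(az).\tag{5}$$
Put $\delta_m=\prod_{i<m}(y^{q^i}-T)^{q^{m-1-i}}$. By induction, $\deg_wG_{m,a}\le q^m$, and $\delta_m$ and $\delta_mG_{m,a}$ lie in $\mathbb F_q[T,y,w]$ with total degree at most $(2m+1)q^m$. This bound is $N^{O(1)}$ when $m=O(\log N)$.

## 3. The technical theorem

Fix the following data:

* an integer $\ell\ge1$ and a polynomial $f\in A_+$ of positive degree;
* $\alpha\in\bar k^s$, $s\ge0$, with $1,\alpha_1,\dots,\alpha_s$ linearly independent over $k$;
* a finite set of nonzero, pairwise non-proportional linear forms $\lambda$ in $z=(z_1,\dots,z_s)$ with coefficients in $A$.

Write $\Psi_N(z)=(\Psi_N(z_1),\dots,\Psi_N(z_s))$.

A *factor sequence* is a sequence $u=(u_M)_{M\ge0}$ in $k[z]$ of the following form. For some $i\in\mathbb Z/\ell$ we have $u_M=1$ when $M\not\equiv i$. For $M\equiv i$, the term $u_M$ is given by one of these formulas:

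* **(a)** $u_M=1-T/y_M$;
* **(b)** $u_M=1+\Psi_M(r)$;
* **(c)** $u_M=1+\Psi_M(\epsilon(\lambda(z)+r))$, where $\epsilon\in\mathbb F_q^\times$ and $(\epsilon,i)\neq(1,0)$.

Here $r\in f^{-1}A$ and $|r|<1$. Put $\gamma(u)=\prod_Mu_M(\alpha)$. No factor vanishes.

A sequence of kind (a) or (b) has a *bracket* $\langle u\rangle:(A/f)^\times\times\mathbb Z/\ell\to\{0,1\}$, a version of Thakur's diamond bracket.

* In case (a), $\langle u\rangle(\rho,d)=1$ if and only if $d-1\equiv i$.
* In case (b), let $c$ be the remainder of $\rho^{-1}fr$ modulo $f$. Then $\langle u\rangle(\rho,d)=1$ if and only if $c$ is monic and $d+\deg c-\deg f\equiv i$.

**Theorem 4.** *Let $u_1,\dots,u_n$ be distinct factor sequences. Suppose that those of kinds (a) and (b) have $\mathbb Q$-linearly independent brackets. Then $\mathbf e(\alpha_1),\dots,\mathbf e(\alpha_s),\gamma(u_1),\dots,\gamma(u_n)$ are algebraically independent over $\bar k$.*

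Order the $u_j$ so that those of kind (c) come last. Fix a multiple $m_0$ of $\ell$ that is at least $\deg f$ and at least the degree of every coefficient of every $\lambda$. **In §§3–6, $N$ runs over the positive multiples of $\ell$.** Put
$$Y_{j,N}=\prod_{M<N+m_0}u_{j,M}(\alpha),\qquad \mathbf Y_N=(Y_{1,N},\dots,Y_{n,N}),\qquad x_N=(T,\,y_N,\,\Psi_N(\alpha),\,\mathbf Y_N).$$

Let $m\ge m_0$. By (5), $u_{j,N+m}$ is obtained by substituting $y=y_N$, $w_0=\theta_N$ and $w_i=\Psi_N(z_i)$ into an expression that does not depend on $N$ and has one of the forms
$$1,\qquad 1-T/y^{q^m},\qquad 1+\sum_{i=0}^sG_{m,a_i}(w_i)\quad(\deg a_i\le m_0).\tag{6}$$

Call a sequence of points $(x_N)$ *tied* if there is a constant $C$ such that, for all large $N$, some nonzero polynomial over $\mathbb F_q$ of total degree $\le N^C$ vanishes at $x_N$. Otherwise call it *free*. Thus free means that for every $C$ there are infinitely many $N$ for which no such polynomial exists.

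Theorem 4 follows at once from two propositions.

**Proposition A.** *If the numbers in Theorem 4 are algebraically dependent, then $(x_N)$ is tied.*

**Proposition B.** *The sequence $(x_N)$ is free.*

## 4. Proof of Proposition A

Suppose that $Q(\mathbf e(\alpha_1),\dots,\mathbf e(\alpha_s),\gamma(u_1),\dots,\gamma(u_n))=0$ with $Q\ne0$. We may take the coefficients of $Q$ in $A$.

Put $d=s+1$, let $X=(\eta,w_1,\dots,w_s)$ be variables, and put $X_N=(\eta_N,\Psi_N(\alpha))$. By (3),
$$\log_q|X_N|\le-q^N+O(1),$$
where $|\cdot|$ is the maximum norm. The sequence $\mathbf Y_N$ converges, so it is bounded.

**Step 1: an analytic hypersurface.** Let $\mathcal R$ be the ring of series $\sum c_\kappa X^\kappa$ over $A[\mathbf e(1/f)]$ in which every conjugate of $c_\kappa$ has absolute value at most $q^{|\kappa|}$. It is $X$-adically complete and contains $\eta$, $T\eta$, the $w_i$ and $\vartheta(\eta)$. For large $N$, evaluation at $X_N$ is a continuous homomorphism $\mathcal R\to\mathbb C_\infty$.

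Substitute $y=-\eta^{1-q}$. Then $T/y^{q^m}\in\mathcal R$ and $(y^{q^m}-T)^{-1}\in\eta\mathcal R$. Let $w\in\mathcal R$ have zero constant term. By induction, $G_{m,a}(w)$ lies in $\eta^{m-\deg a}\mathcal R$ and has zero constant term.

So the infinite products arising from (3), and from (6) with $w_0=\vartheta(\eta)$, converge in $\mathcal R$. We obtain series $S_i,R_j\in\mathcal R$ with constant term $1$ such that, for large $N$,
$$\mathbf e(\alpha_i)=-\eta_N^{-1}\Psi_N(\alpha_i)\,S_i(X_N),\qquad \gamma(u_j)=Y_{j,N}\,R_j(X_N).$$
Put
$$F_0(X,Y)=\eta^{\deg Q}\,Q(-w_1S_1/\eta,\dots,-w_sS_s/\eta,\;Y_1R_1,\dots,Y_nR_n).$$
Then $F_0(X_N,\mathbf Y_N)=0$. Also $F_0\neq0$: after the substitution $w_i=\eta v_i$, the coefficient of $\eta^{\deg Q}$ is $Q(-v,Y)$.

Let $F$ be the product of the conjugates of $F_0$ under $\operatorname{Gal}(k(\mathbf e(1/f))/k)$. Then $0\neq F\in A[[X]][Y]$, and the coefficient of $X^\kappa Y^\mu$ in $F$ has degree at most $|\kappa|+O(1)$. For large $N$ we have $F(X_N,\mathbf Y_N)=0$.

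**Step 2: the auxiliary polynomial.** Let $a$ be the order of $F$ in $X$, and $b$ its degree in $Y$. Let $\mathcal V(J,L)$ be the space of polynomials in $k[X,Y]$ of total degree $<J$ in $X$ and degree $<L$ in each $Y_j$. Its dimension is $\binom{J+d-1}{d}L^n$. Take
$$L=N^{2d+1},\qquad J=N^2L.$$

Multiply by $F$ and delete the terms of $X$-degree $\ge J$. This defines a map $\mathcal V(J-a,L-b)\to\mathcal V(J,L)$, which is injective because orders in $X$ add. Its cokernel has dimension
$$O(J^{d-1}L^n+J^dL^{n-1})=O(L^{d+n}/N).$$
For large $N$ this is less than $L^{d+n}/d!\le\dim\mathcal V(L,L)$. So there are $0\ne P\in\mathcal V(L,L)$ and $W\in\mathcal V(J-a,L-b)$ such that $P-FW$ has order $\ge J$ in $X$.

This condition is a linear system in $N^{O(1)}$ unknowns, with coefficients in $A$ of degree $O(J)$. Every nonzero solution has $P\neq0$. By Cramer's rule we may take the coefficients of $P$ and $W$ in $A$, of degree $N^{O(1)}$.

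The coefficient of $X^\kappa Y^\mu$ in $P-FW$ then has degree at most $|\kappa|+N^{O(1)}$. Since $F(X_N,\mathbf Y_N)=0$, we get for large $N$
$$\log_q|P(X_N,\mathbf Y_N)|\le N^{O(1)}-J(q^N-O(1))\le-\tfrac12N^2Lq^N.\tag{7}$$

**Step 3: Liouville's inequality.** For $x$ in the fixed function field $k(\tilde T,\alpha)$, let $\operatorname{ht}x$ be the degree of its divisor of poles. If $x\ne0$, then $\log_q|x|\ge-O(\operatorname{ht}x)$.

For fixed $\beta$, (1) gives $\operatorname{ht}\Psi_{M+1}(\beta)\le q\operatorname{ht}\Psi_M(\beta)+O(q^M)$. Hence $\operatorname{ht}\Psi_M(\beta)=O((M+1)q^M)$. So every coordinate of $(X_N,\mathbf Y_N)$ has height $O(Nq^N)$, and
$$\operatorname{ht}P(X_N,\mathbf Y_N)=O(NLq^N).$$
Comparing with (7), we find $P(X_N,\mathbf Y_N)=0$ for all large $N$.

Finally, $\prod_{\epsilon\in\mathbb F_q^\times}P(\epsilon\eta,w,Y)$ is a nonzero polynomial in $T$, $\eta^{q-1}=-1/y$, $w$ and $Y$. Multiplying by a power of $y$ gives a nonzero polynomial over $\mathbb F_q$ of degree $N^{O(1)}$ that vanishes at $x_N$. ∎

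## 5. Proof of Proposition B when $n=0$

### 5.1. The kernel of $G_h$

Let $\Omega$ be an algebraic closure of $K_0$, and put $O_h=\mathbb F_q[t]/(t^h)$ for $h\ge1$. If $\deg a\le m$, write $a^*=t^ma(1/t)$.

**Lemma 5.** *There is an injective $\mathbb F_q$-linear map $\iota:O_h\to\Omega$ with the following properties.*

1. *$G_h\circ\iota=0$.*
2. *If $\deg a_i\le m$ and $\sum a_i^*b_i=0$ in $O_h$, then $\sum G_{m,a_i}(\iota b_i)=0$.*
3. *There is a surjective homomorphism $\chi:\operatorname{Aut}(\Omega/K_0)\to1+tO_h$ with $\sigma(\iota b)=\iota(\chi(\sigma)b)$.*

*Proof.* Let $\mathbb F_q$-linear polynomials act on $\Omega[[t]]$ coefficientwise, and write $B^{(1)}$ for the coefficientwise $q$-th power of $B$. By solving successive Artin–Schreier equations, choose $\Theta\in1+t\Omega[[t]]$, with coefficients separable over $K_0$, such that
$$(1-yt)\Theta^{(1)}=(1-Tt)\Theta .$$
Put $B_m=\Theta/\prod_{i<m}(1-y^{q^i}t)$. Then $B_m=(1-y^{q^m}t)B_{m+1}$ and $B_m^{(1)}=(1-Tt)B_{m+1}$. The recursions of §2 now give first $G_m(\Theta)=t^mB_m$, and then $G_{m,a}(\Theta)=a^*B_m$.

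Define $\iota(b)$ to be the coefficient of $t^{h-1}$ in $b\Theta$. Then $G_{m,a}(\iota b)$ is the coefficient of $t^{h-1}$ in $a^*bB_m$. This gives properties 1 and 2. If $b\neq0$ has lowest term $ct^j$, then $G_{h-1-j}(\iota b)=c$. So $\iota$ is injective.

The series $\sigma(\Theta)/\Theta$ is fixed by $B\mapsto B^{(1)}$, so it lies in $1+t\mathbb F_q[[t]]$. Let $\chi(\sigma)$ be its class in $O_h$. The order of the image of $\chi$ is the degree over $K_0$ of the field generated by the coefficients of $\Theta\bmod t^h$.

Write $1/\Theta=\sum c_jt^j$. Then $c_0=1$ and
$$c_j^q-c_j=Tc_{j-1}^q-yc_{j-1}.$$
Extend the valuation $-\deg_y$ from $K_0$ to $\Omega$. Induction gives $\deg_yc_j=q^{-1}+\dots+q^{-j}$, because $yc_{j-1}$ dominates on the right. This fraction has exact denominator $q^j$. Hence the field has degree at least $q^{h-1}=\#(1+tO_h)$, and $\chi$ is surjective. ∎

### 5.2. Hypersurfaces whose degree does not grow

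We use the following *grid bound*. If $Z\subset\Omega^s$ is closed of pure dimension $d$, and $V_1,\dots,V_s\subset\Omega$ each have $R$ elements, then
$$\#\big(Z\cap(V_1\times\dots\times V_s)\big)\le\deg Z\cdot R^d.$$
To prove it, assume that $Z$ is irreducible and $d>0$. Choose a coordinate $w_i$ that is nonconstant on $Z$, cut by the hyperplanes $w_i=v$ for $v\in V_i$, and use Bézout's theorem and induction.

**Lemma 6.** *Let $s\geq1$, and let $P,P'\in K_0[w_1,\dots,w_s]$ be nonzero of degree at most $\Delta$. Suppose that $q^h>(q\Delta)^{4s^2}$ and that $P$ divides $P'(G_h(w_1),\dots,G_h(w_s))$. Let $Z\subset\Omega^s$ be an irreducible component of $\{P=0\}$.*

*Then there are $m\le h$ and $a_1,\dots,a_s\in A$, of degree $\le m$ and not all zero, such that $\phi(w)=\sum G_{m,a_i}(w_i)$ is constant on $Z$.*

*Proof.* If $s=1$, then $Z$ is a point. So let $s\ge2$. Write $O=O_h$, fix $z_0\in Z$, and consider the additive group
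$$S=\{b\in O^s: Z+\iota(b)=Z\}.$$
By Lemma 5, every translate $Z+\iota(b)$ is a component of the hypersurface $P'\circ G_h=0$, which has degree at most $\Delta q^h$. So $[O^s:S]\le\Delta q^h$. On the other hand $z_0+\iota(S)\subset Z$, and the grid bound applies. Thus
$$q^{h(s-1)}/\Delta\le\#S\le\Delta q^{h(s-1)}.\tag{8}$$

The stabilizer of $Z$ in $\operatorname{Aut}(\Omega/K_0)$ has index at most $\Delta$. Its image under $\chi$ lies in the subring $B=\{c\in O:cS\subset S\}$. Since $\chi$ is surjective, $[O:B]\le q\Delta$.

Let $\tilde S\subset O^s$ be the $O$-module generated by $S$. Every submodule of $O^s$ can be generated by $s$ elements. By Nakayama's lemma, $\tilde S$ has generators $g_1,\dots,g_s$ in $S$. Since $\sum Bg_i\subset S$, we get $[\tilde S:S]\le(q\Delta)^s$. By (8),
$$\#(O^s/\tilde S)\ge q^h/(q\Delta)^{s+1}>1.$$
The module $O^s/\tilde S$ is a sum of at most $s$ cyclic modules. So it has a quotient $O_r$ with $1\le r\le h$ and
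$$q^{sr}\ge q^h/(q\Delta)^{s+1}.\tag{9}$$
Hence there is $c\in O_r^s$, with a unit coordinate, such that $c\cdot b=0$ in $O_r$ for all $b\in S$.

Put $m=\lfloor(s-1)r/s\rfloor$. The vectors in $\mathbb F_q[t]^s$ of degree $\le m$ form a space of dimension
$$s(m+1)>(s-1)r=\dim_{\mathbb F_q}(O_r^s/O_rc).$$
So some nonzero such vector $a^*=(a_1^*,\dots,a_s^*)$ is congruent modulo $t^r$ to a multiple of $c$. This defines the $a_i$, and hence $\phi$.

We have $a^*\cdot S\subset t^rO$. Therefore $S_0=\{b\in S:a^*\cdot b=0\}$ satisfies
$$\#S_0\ge q^{r-h}\,\#S\ge q^{h(s-2)+r}/\Delta.$$
By Lemma 5, $z_0+\iota(S_0)$ lies in $Z\cap\{\phi=\phi(z_0)\}$.

Suppose that $\phi$ is not constant on $Z$. Then this intersection has pure dimension $s-2$ and degree at most $\Delta q^m$. The grid bound gives $q^{r-m}\le\Delta^2$. Since $r-m\ge r/s$, we get $q^r\le\Delta^{2s}$. Now (9) gives $q^h\le(q\Delta)^{2s^2+s+1}$, contrary to the hypothesis. ∎

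### 5.3. Poles of Carlitz polynomials at irrational points

Put $\kappa=[k(\alpha):k]$. An element of $\bar k$ is *integral at* a prime $v$ if it is integral over the local ring $A_{(v)}$.

**Lemma 7.** *Let $\beta=\sum a_i\alpha_i$, where the $a_i\in A$ have degree $\le m$ and are not all zero. Let $d\equiv1\pmod\kappa$ and $M\ge d$. Then $\Psi_M(\beta)$ is integral at no more than*
$$\big(\tfrac12+o(1)\big)\,q^d/d+O(m+1)$$
*monic primes of degree $d$. The error terms depend only on $\alpha$, and $o(1)$ refers to $d\to\infty$.*

*Proof.* Discard the finitely many primes at which some $\alpha_i$ is not integral. Let $v$ be another prime of degree $d$ at which $\Psi_M(\beta)$ is integral. Descending with the recursion in (1), we see that $\Psi_d(\beta)$ is integral at $v$.

Extend $\operatorname{ord}_v$ to $\bar k$. The prime $v$ divides $D_d$, and the elements of $A_{<d}$ are distinct modulo $v$. The definition of $\Psi_d$ therefore shows that
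$$\text{for each conjugate }\beta'\text{ of }\beta\text{ there is }a\in A\text{ with }\operatorname{ord}_v(\beta'-a)\ge1.\tag{10}$$
Note that $\beta\notin k$. Write its minimal polynomial as $g(X^{p^j})$ with $g$ separable. The coefficients of $g$ have height $O(m+1)$.

Suppose first that $\deg g=1$. Then $j\ge1$, and $b=\beta^{p^j}\in k$ is not a $p$-th power. So $db/dT\ne0$. By (10), $\operatorname{ord}_v(b-a^{p^j})\ge2$ for some $a\in A$. Hence $v$ divides the numerator of $db/dT$. There are $O(m+1)$ such primes.

Suppose now that $\deg g\ge2$. By (10), $g$ splits into linear factors modulo $v$. Apart from the $O(m+1)$ primes dividing the discriminant of $g$, the prime $v$ then splits completely in $K'=k(\beta^{p^j})$. This is one of the finitely many nontrivial separable extensions of $k$ inside $k(\alpha)$.

Let $\mathbb F_{q^c}$ be the constant field of $K'$. If $c>1$, then $c\mid\kappa$ and so $c\nmid d$. In that case no prime of degree $d$ splits completely. If $c=1$, each split prime gives at least two places of $K'$ of degree $d$, and (R1) gives the bound. ∎

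### 5.4. The induction on $s$

We show that $x_N=(T,y_N,\Psi_N(\alpha))$ is free. For $s=0$ this holds because no nonzero polynomial of degree $<q^{N+1}$ vanishes at $(T,y_N)$.

Let $s\ge1$, and let $x'_N$ be $x_N$ with its last coordinate removed. By induction $(x'_N)$ is free. Suppose that $(x_N)$ is tied. For all large $N$, choose an irreducible $P_N\in\mathbb F_q[T,y,w_1,\dots,w_s]$ of degree $\le N^{C_0}$ that vanishes at $x_N$. Here $C_0$ is a fixed positive integer.

Put $\Delta=(2N)^{C_0}$, and let $h=O(\log N)$ be the least multiple of $\ell$ with $q^h>(q\Delta)^{4s^2}$. By (5), the nonzero polynomial
$$\tilde P=\delta_h^{\Delta}\,P_{N+h}\big(T,y^{q^h},G_h(w_1),\dots,G_h(w_s)\big)$$
also vanishes at $x_N$. There is $C_1$, independent of $N$, such that $P_N$, $\tilde P$ and their resultant with respect to $w_s$ have degree at most $N^{C_1}$.

Take $N$ large and such that no nonzero polynomial of degree $\le N^{C_1}$ vanishes at $x_N'$. Then $P_N$ and $\tilde P$ both involve $w_s$. Their resultant vanishes at $x'_N$, so it is zero. Hence $P_N\mid\tilde P$.

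Let $Z$ be the zero set of an irreducible factor of $P_N$ in $\Omega[w]$ that involves $w_s$. Lemma 6 gives $m\le h$ and $\phi=\sum G_{m,a_i}(w_i)$, constant on $Z$. Put $\beta=\sum a_i\alpha_i$. We will show that $\Psi_{N+m}(\beta)$ has too few poles.

Let $b(T,y,w_1,\dots,w_{s-1})$ be the leading coefficient of $P_N$ in $w_s$. Choose $c\in\{1,T,\dots,T^\Delta\}^{s-1}$ with $b_0(T,y):=b(T,y,c)\ne0$. Then $\deg b_0\le\Delta^2$. The leading coefficient in $w_s$ of the equation of $Z$ divides $b$, so $Z$ contains a point $(c,\zeta)$. Since $P_N(c,\zeta)=0$, the element $\zeta$ is integral over
$$R=\mathbb F_q[T,y,(b_0\delta_m)^{-1}].$$

So the constant value $\phi(c,\zeta)$ of $\phi$ on $Z$ is a root of a monic polynomial $g\in R[X]$. Then $g(\phi(w))$ vanishes on $Z$. As $P_N$ is irreducible over $K_0$, it divides $g(\phi(w))$ in $K_0[w]$. By Gauss's lemma it does so in $R[w]$.

Now evaluate at $x_N$, which is allowed because $b_0\delta_m$ does not vanish at $(T,y_N)$. By (5), $\phi(x_N)=\Psi_{N+m}(\beta)$. We conclude that $\Psi_{N+m}(\beta)$ is integral at every prime that does not divide
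$$b_0(T,y_N)\prod_{j=1}^m\big(T^{q^{N+j}}-T\big).$$

Choose $d\equiv1\pmod\kappa$ with $3N/4\le d<3N/4+\kappa$. No prime of degree $d$ divides $T^{q^{N+j}}-T$, because $d<N+j<2d$. If a prime of degree $d$ divides $b_0(T,y_N)$, then it divides $b_0(T,T^{q^{N+1-d}})$. This last polynomial is nonzero and has degree at most $\Delta^2q^{N/4+1}=o(q^d/d)$.

Thus $\Psi_{N+m}(\beta)$ is integral at $(1-o(1))q^d/d$ primes of degree $d$. Since $m=O(\log N)$, this contradicts Lemma 7. ∎

## 6. Proof of Proposition B in general

We use induction on $n$, starting from §5. Let $n\ge1$, and let $x_N'$ be $x_N$ without the coordinate $Y_{n,N}$. By induction $(x'_N)$ is free. Suppose that $(x_N)$ is tied.

### 6.1. Adjoining $\theta_N$

Put $Y'=(Y_1,\dots,Y_{n-1})$. Let $\mathcal B_N(D)\subset k[z,Y']$ be the set of elements $Q(T,y_N,\theta_N,\Psi_N(z),Y')$, where $Q$ is a polynomial over $\mathbb F_q$ of degree $\le D$.

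**Claim.** *For every $C$ there are infinitely many $N$ such that no nonzero element of $\mathcal B_N(N^C)$ vanishes at $(\alpha,\mathbf Y_N)$.*

*Proof.* We have $\Psi_{N+m_0}(1)=0$. By (5), $\theta_N$ is therefore a root of the fixed nonzero polynomial $\delta_{m_0}G_{m_0,f}$ specialized at $y=y_N$. Let $b(T,y)$ be the leading coefficient of this polynomial. Then $b_N=b(T,y_N)\neq0$ for large $N$, and $b_N\theta_N$ is a root of the specialization of a fixed monic polynomial $g\in\mathbb F_q[T,y][W]$.

Let $0\neq R\in\mathcal B_N(D)$. Apply the Cayley–Hamilton theorem in the free $\mathbb F_q[T,y,w,Y']$-module $\mathbb F_q[T,y,w,Y'][W]/(g)$. It shows that $b_N^DR$ satisfies a monic equation whose coefficients are polynomials over $\mathbb F_q$, of degree $O(D)$, in $T,y_N,\Psi_N(z),Y'$.

Since $k[z,Y']$ is a domain, $R$ divides the lowest nonzero coefficient of this equation. If $R$ vanishes at $(\alpha,\mathbf Y_N)$, so does that coefficient. This gives a nonzero polynomial of degree $O(D)$ vanishing at $x'_N$. The claim now follows from the freeness of $(x'_N)$. ∎

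### 6.2. A common factor

For all large $N$, choose a nonzero $P_N\in\mathbb F_q[T,y,w,Y]$ of degree $\le N^{C_0}$ that vanishes at $x_N$. Since $Y_{n,N}\neq0$, we may assume that $Y_n\nmid P_N$.

Put $\Delta=(2N)^{C_0}$. Let $h=O(\log N)$ be the least multiple of $\ell$ with
$$h\ge10\ell(\log_2\Delta+m_0+1).$$
Define elements of $k[z,Y]$ by
$$P=P_N(T,y_N,\Psi_N(z),Y),\qquad P'=P_{N+h}(T,y_{N+h},\Psi_{N+h}(z),Y),$$
$$U_j=\prod_{N+m_0\le M<N+m_0+h}u_{j,M},\qquad \tilde P=P'(z,U_1Y_1,\dots,U_nY_n).$$
For large $N$ these are nonzero and $Y_n\nmid P$, because $\Delta<q^{N+1}$. Since $Y_{j,N+h}=U_j(\alpha)Y_{j,N}$, both $P$ and $\tilde P$ vanish at $(\alpha,\mathbf Y_N)$.

Multiply $\tilde P$ by an element of $k^\times$ to clear the denominators in (5) and (6). Then the coefficients of $P$ and $\tilde P$ with respect to $Y_n$, and their resultant, lie in $\mathcal B_N(N^{C_1})$ for a fixed $C_1$.

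Take a large $N$ as in the Claim, with $C=C_1$. Then $P$ and $\tilde P$ both involve $Y_n$, and their resultant is zero. So they have a common irreducible factor $H\in k[z,Y]$ that involves $Y_n$. There is then an irreducible factor $H'\in k[z,Y]$ of $P'$ such that $H(z,Y)$ and $H'(z,U_1Y_1,\dots,U_nY_n)$ are proportional over $k(z)$.

Order the monomials in $Y$ lexicographically, comparing exponents of $Y_n$ first. The polynomials $H$ and $H'$ have the same highest monomial $Y^{\mu^+}$ and the same lowest monomial $Y^{\mu^-}$. Let $c_\pm\in k[z]$ be their coefficients in $H$, and $c'_\pm\in k[z]$ their coefficients in $H'$. Put $\mu=\mu^+-\mu^-$. Since $Y_n\nmid H$, we have $\mu_n>0$. Also
$$\frac{c_+}{c_-}=\frac{c'_+}{c'_-}\prod_jU_j^{\mu_j}.\tag{11}$$

We record two facts.

* **(H1)** $H$ has degree at most $\Delta q^N$ in $z$, since it divides $P$.
* **(H2)** $H'$ is invariant under translation of $z$ by a subgroup $\Lambda\subset A_{<N+h}^s$ of index at most $\Delta$.

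To see (H2), note that translations by $A_{<N+h}^s$ fix $P'$. So they permute, up to scalars, its irreducible factors involving $Y$, of which there are at most $\Delta$. The stabilizer of the line $kH'$ is a finite $p$-group, so it acts trivially on that line.

### 6.3. The case where $u_n$ is of kind (c)

Let $(\lambda,r,\epsilon,i)$ be the data of $u_n$. For $x\in A$, let $\operatorname{ord}_x$ denote the order along the hyperplane $\lambda(z)+r=x$. Say that $x\ne0$ has *type* $(\epsilon',i')$ if $-\epsilon'x$ is monic and $\deg x\equiv i'\pmod\ell$.

Suppose that $N+h/2\le\deg x<N+h$. By (1), $\operatorname{ord}_xU_j=1$ if $u_j$ has data $(\lambda,r,\epsilon',i')$, where $(\epsilon',i')$ is the type of $x$. For every other $j$ we have $\operatorname{ord}_xU_j=0$. Therefore
$$\operatorname{ord}_x\prod_jU_j^{\mu_j}=\begin{cases}\mu_n&\text{if $x$ has type }(\epsilon,i),\\ 0&\text{if $x$ has type }(1,0).\end{cases}\tag{12}$$

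We claim that $\lambda(\Lambda)$ contains elements of every type with degree in $[N+h/2,N+h)$. Choose a coordinate whose coefficient $a$ in $\lambda$ is nonzero. The group $\Lambda$ meets that coordinate axis in a subgroup $\Lambda_1\subset A_{<N+h}$ of index at most $\Delta$.

For $d<N+h$, the coefficients of $T^d$ in the elements of $\Lambda_1$ of degree $\le d$ form a subgroup of $\mathbb F_q$. The product of the indices of these subgroups is the index of $\Lambda_1$. So at most $\log_2\Delta$ of them are proper. By the choice of $h$, every class modulo $\ell$ contains some $d\in[N+h/2,N+h-m_0)$ for which the subgroup is all of $\mathbb F_q$. Since $a\Lambda_1\subset\lambda(\Lambda)$ and $\deg a\le m_0$, the claim follows.

Choose such elements $b,b'\in\lambda(\Lambda)$, of types $(\epsilon,i)$ and $(1,0)$ respectively. By (H1), $c_+c_-$ vanishes on at most $2\Delta q^N$ hyperplanes. Since $q^{N+h/2}>4\Delta q^N$, there is $x\in A$ of degree $<N+h/2$ with
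$$\operatorname{ord}_{x+b}(c_+c_-)=\operatorname{ord}_{x+b'}(c_+c_-)=0.$$
By (H2), $\operatorname{ord}_{x+b}(c'_+/c'_-)=\operatorname{ord}_{x+b'}(c'_+/c'_-)$.

The elements $x+b$ and $x+b'$ have the same degrees and types as $b$ and $b'$. So (11) and (12) give $\mu_n=0$, a contradiction.

### 6.4. The case where $u_n$ is of kind (a) or (b)

Now every $u_j$ is of kind (a) or (b), so every $U_j$ lies in $k^\times$. Hence $H'$, like $H$, has degree at most $\Delta q^N$ in $z$. By (H2), it is invariant under at least $q^{N+h}/\Delta>\Delta q^N$ translations of each variable $z_i$. So $H'$ does not depend on $z$, and neither does $H$.

The monomials in $\Psi_N(z_1),\dots,\Psi_N(z_s)$ are linearly independent over $k$. Therefore $H$ divides $Q(T,y_N,Y)$, where $Q\in\mathbb F_q[T,y,Y]$ is any nonzero coefficient of $P_N$ as a polynomial in $w$. Likewise $H'$ divides $Q'(T,y_{N+h},Y)$ for some $Q'\neq0$. Both $Q$ and $Q'$ have degree at most $\Delta$.

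**Choice of a prime.** Fix an element of $(A/f)^\times\times\mathbb Z/\ell$. Represent it as $(\rho,d)$, where $d$ is an integer with $N+h/3\le d\le N+2h/3$.

Let $b\in\mathbb F_q[T,y]$ be nonzero of degree $\le\Delta$, and let $v$ be a prime of degree $d$. Since $T^{q^d}\equiv T\pmod v$,
$$v\mid b(T,y_N)\ \Rightarrow\ v\mid b(T^{q^{d-N-1}},T),\qquad v\mid b(T,y_{N+h})\ \Rightarrow\ v\mid b(T,T^{q^{N+h+1-d}}).$$
Both $q^{d-N-1}$ and $q^{N+h+1-d}$ exceed $\Delta$. So the two polynomials on the right are nonzero, and they have degree $N^{O(1)}$.

By (R2), we can therefore choose a monic prime $v\equiv\rho\pmod f$ of degree $d$ that divides no nonzero coefficient of $Q(T,y_N,Y)$ or of $Q'(T,y_{N+h},Y)$.

The Gauss norm at $v$ is multiplicative, and so are highest and lowest coefficients. Thus, if the highest and lowest coefficients of a polynomial attain its Gauss norm, the same is true of each of its factors. Hence $c_+/c_-$ and $c'_+/c'_-$ are units at $v$. By (11),
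$$\sum_j\mu_j\operatorname{ord}_vU_j=0.\tag{13}$$

**Computation of the orders.** We claim that $\operatorname{ord}_vU_j=\langle u_j\rangle(\rho,d)$. The indices $M$ occurring in $U_j$ satisfy $M+\deg f<2d$, and they include the whole interval $[d-\deg f,d-1]$.

In case (a), $v$ divides $y_M-T$ only when $M=d-1$, and then exactly once. This gives the claim.

In case (b), write
$$1+\Psi_M(r)=\prod_{a\in A_+,\ \deg a=M}\frac{fa+fr}{fa}.$$
No numerator or denominator is divisible by $v^2$, because each has degree $<2d$.

* If $M\ge d$, exactly $q^{M-d}$ numerators and $q^{M-d}$ denominators are divisible by $v$. The order is $0$.
* If $M<d$, no denominator and at most one numerator is divisible by $v$. Such a numerator exists exactly when $fa+fr=vc$ for some monic $a$ of degree $M$ and some monic $c$ of degree $M+\deg f-d<\deg f$. This says that the remainder $c$ of $\rho^{-1}fr$ modulo $f$ is monic and that $M=d+\deg c-\deg f$.

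Summing over $M\equiv i$ gives the claim.

By (13), $\sum_j\mu_j\langle u_j\rangle(\rho,d)=0$. The vector $\mu\ne0$ does not depend on $(\rho,d)$. This contradicts the linear independence of the brackets. Proposition B and Theorem 4 are proved. ∎

## 7. Proofs of the main results

**Lemma 8.** *The brackets span a space of dimension at least $1+(\ell-\frac1{q-1})\varphi(f)$.*

*Proof.* Translation in the group $(A/f)^\times\times\mathbb Z/\ell$ permutes the brackets. So their complex span $W$ contains every character $\chi(\rho)\zeta^d$, $\zeta^\ell=1$, at which some bracket has a nonzero Fourier coefficient. The brackets of kind (a) give all characters with $\chi=1$.

Let $\chi\ne1$ have conductor $g$. Take $u$ of kind (b) with $r=1/g$ and $i=0$. Then
$$\sum_{\rho,d}\langle u\rangle(\rho,d)\,\chi(\rho)^{-1}\zeta^{-d}=\frac{\varphi(f)}{\varphi(g)}\,\zeta^{-\deg g}L(\zeta,\chi).$$
By (R3), $W$ omits at most $\varphi(f)/(q-1)-1$ of the $\ell\varphi(f)$ characters. ∎

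The numbers $\gamma(u)$ of kinds (a) and (b) lie in $E_{f,\ell}$. To see this, put $\nu^{(i)}=1+q^i/(1-q^\ell)$. For $0\le i<\ell$ and $r\ne0$, these numbers are respectively
$$\frac{\Gamma_{\rm ari}(\nu^{(i+1)})}{\Gamma_{\rm ari}(\nu^{(i)})^q}\qquad\text{and}\qquad\Pi_i(r)^{-1}=\big(r\,\Gamma(r,\nu^{(i)})\,\Gamma_{\rm ari}(\nu^{(i)})\big)^{-1}.$$

Choose sequences of kinds (a) and (b) whose brackets form a basis of $W$. By Theorem 4, Lemma 8 and (W), their values form a transcendence basis of $E_{f,\ell}$ over $\bar k$. Only the upper bound in (W) is used here. Applying Theorem 4 again, we obtain:

> $(*)$ The numbers $\mathbf e(\alpha_1),\dots,\mathbf e(\alpha_s)$, together with all the $\gamma(u)$ of kind (c), are algebraically independent over $E_{f,\ell}$.

**The standard functional equations.** Write $F\sim F'$ if $F/F'$ is an element of $\mathcal E^\times$ times a product of integer powers of affine forms over $k$. For $a\in A$ and $g\in A_+$,
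$$\Pi_i(z+a)\sim\Pi_i(z),\qquad \prod_{\epsilon,i}\Pi_i(\epsilon z)=\frac{\varpi z}{\mathbf e(z)},\qquad \Pi_{i+\deg g}(gz)\sim\prod_{b\in A_{<\deg g}}\Pi_i(z+b/g).$$
These are the translation, reflection and multiplication formulas. The first two follow from (1) and the product for $\mathbf e$. The third follows from the identity [ABP, §5.3.3]
$$1+\Psi_{M+\deg g}(gz)=\prod_{b\in A_{<\deg g}}\frac{1+\Psi_M(z+b/g)}{1+\Psi_M(b/g)}.$$

**Proof of Theorem 1.** Part (i) follows from $(*)$, since $f$ and $\ell$ are arbitrary.

For (ii), a relation would involve finitely many $r$, finitely many $\mathbf e(\beta)$, and coefficients in some $E_{f,\ell'}$ with $\ell\mid\ell'$. The listed numbers for $\ell$ are products over disjoint nonempty sets of the listed numbers for $\ell'$. So we may assume that $\ell=\ell'$.

Choose $\alpha$, with $1,\alpha_1,\dots,\alpha_s$ linearly independent over $k$, such that all these $\beta$ and all the $\xi_j$ lie in $k+\sum A\alpha_i$. Then each $\mathbf e(\beta)$ lies in $\bar k[\mathbf e(\alpha_1),\dots,\mathbf e(\alpha_s)]$.

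Write $\xi_j=\lambda_j(\alpha)+r_j$ with $r_j\in k$. The linear forms $\lambda_j$ are nonzero and pairwise non-proportional. Enlarge $f$ to clear the denominators of all the $r$ and $r_j$. By the translation formula, the numbers in the relation are, up to factors in $\bar k^\times$, the inverses of the values of distinct sequences of kind (c). Now $(*)$ applies. ∎

**Proof of Corollary 2.** Take $\ell=1$. If $q>2$, choose $\epsilon\neq1$ and apply Theorem 1(ii) to the points $\xi_j/\epsilon$. This gives (b), and hence the first assertion of (a). If $q=2$, then $\Gamma(\xi)=\varpi/\mathbf e(\xi)$, and Theorem 1(i) applies. The second assertion of (a) follows, using [BP] for $\beta\in k\setminus A$.

For (c), the translation and reflection formulas show that the field is generated by three families:

* $\varpi$ and the values on $f^{-1}A$, which have transcendence degree $1+\frac{q-2}{q-1}\varphi(f)$ by [ABP];
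* the $\mathbf e(\xi_j)$, which are algebraic over those $s$ of them that correspond to a basis of the span of the $\xi_j$ in $\bar k/k$;
* the $n(q-2)q^{\deg f}$ numbers $\Pi(\epsilon(\xi_j+r))$ with $\epsilon\ne1$, $r\in f^{-1}A$ and $|r|<1$.

By Theorem 1 the three contributions add. ∎

**Proof of Corollary 3.** Choose pairwise non-proportional linear forms $\lambda$ over $k$ such that each $L_j$ equals $\epsilon g\lambda+r$ for one of them, with $\epsilon\in\mathbb F_q^\times$, $g\in A_+$ and $r\in k$. Rescale $z$ and $\alpha$ by an element of $k^\times$ so that these forms have coefficients in $A$. Take $\ell=1$, or in the two-variable case take $\ell$ to be a common eventual period of the digits of the $\nu_j-1$.

By the multiplication and translation formulas, each of our Γ-functions is $\sim$ to a monomial in the functions $\Pi_i(\epsilon(\lambda(z)+r))$ with $|r|<1$. Use the reflection formula to eliminate the factors with $(\epsilon,i)=(1,0)$. This introduces the functions $\mathbf e(\lambda(z)+r)$, which are nonzero polynomials over $\bar k$ in $\mathbf e(z_1),\dots,\mathbf e(z_s)$.

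So there are products $\rho_j$ of integer powers of affine forms over $k$, and rational functions $\Phi_j$ over $\mathcal E$, such that $F_j(z)=\Phi_j(\mathbf b(z))$. Here $\mathbf b(z)$ is the list consisting of $\mathbf e(z_1),\dots,\mathbf e(z_s)$ and the remaining functions $\Pi_i(\epsilon(\lambda(z)+r))$. No nonzero affine form over $k$ vanishes at $\alpha$, so the $\rho_j$ are finite and nonzero there.

By Theorem 1, the entries of $\mathbf b(\alpha)$ are algebraically independent over $\mathcal E$. Hence $Q(F_1(\alpha),\dots,F_n(\alpha))=0$ forces $Q(\Phi_1,\dots,\Phi_n)=0$, and so $Q(F_1(z),\dots,F_n(z))\equiv0$. The converse follows by evaluating at $\alpha$. ∎
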